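\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm,bottom=3.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}

\title[Optimality of the Kelvin cell]{The Kelvin cell has least area\\ among simply connected lattice tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
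We prove that the Kelvin cell has the least boundary area among all topological balls of unit volume that tile $\R^3$ by lattice translations. No assumption is made on the lattice, on convexity or symmetry, or on the number of faces. Equivalently, Kelvin's foam is a spine of least area among all flat three-tori of unit volume. The main step compares the area of a foam with the length of its edges, and shows that a foam of small area has at most fourteen neighbours per cell. A symmetrization then leads to a capillarity problem in a box, which we solve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In 1887 Lord Kelvin \cite{Kelvin} asked how to divide space into cells of equal volume with the least area of interfaces. He proposed a foam whose cells are the translates of a slightly curved truncated octahedron. The planar version of his question was settled by Hales \cite{Hales}. In space, Weaire and Phelan \cite{WP} found a better foam with cells of two shapes, and Kusner and Sullivan \cite{KS} made the comparison rigorous. This leaves open whether Kelvin's foam is the best of its own kind, that is, among foams whose cells are the lattice translates of a single cell.

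The variational theory of such foams starts with Choe \cite{Choe}. He proved existence and regularity of fundamental domains of least boundary area, both among all fundamental domains and among the simply connected ones (see also \cite{MNPR}). Cesaroni and Novaga \cite{CN22,CN23} treated general perimeters and let the lattice vary, and Nobili and Novaga \cite{NN} allowed several cells of unequal volumes. These works do not identify the minimizers of the classical perimeter in $\R^3$, and the optimality of Kelvin's cell is recorded as open in \cite{CN23}. The convex case was solved very recently by Hales and Song \cite{HS} and by Cesaroni and Novaga \cite{CN26}: the best convex lattice tile of unit volume is the regular truncated octahedron, with area $5.3147\ldots$ The Kelvin cell $\KK$ of unit volume is not convex, and $\Per(\KK)\approx5.306$.

\medskip

Here we solve the problem
\begin{equation}\label{main}
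\inf_G\,\inf\big\{\Per(D)\colon D\text{ is a fundamental domain for $G$, homeomorphic to a ball}\big\},
\end{equation}
where $G$ runs over the lattices of $\R^3$ of unit volume and $D$ has piecewise smooth boundary. We show in Theorem \ref{thm:main} that \emph{the value of \eqref{main} is $\Per(\KK)$, and only the body-centered cubic lattice attains it.}

\medskip

Convex lattice tiles come in five combinatorial types. Curved ones come in infinitely many, and this is the main difficulty. We overcome it by looking at the edges of the foam, where three faces meet. For a foam in equilibrium with cell $D$ of unit volume, the length $L$ of the edges in one period satisfies
\[
3\sqrt3\,L\le\Per(D)^2,
\]
see Proposition \ref{prop:length}. On the other hand, each neighbour of $D$ forces a flow along the edges, and many neighbours force $L$ to be large. Together these facts give Theorem \ref{thm:fourteen}: if $\Per(D)\le5.312$, then $D$ has at most fourteen neighbours, arranged as in Kelvin's foam.

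For such tiles we bound the area from below by an anisotropic perimeter of the union of every second cell. Steiner symmetrization of this set makes the lattice rectangular (Proposition \ref{prop:box}). The remaining problem leads to a minimal hexagon in a box, which we determine from its Gauss map in Theorem \ref{thm:box}.

\medskip

Several ingredients have classical models. Proposition \ref{prop:length} is an analogue for foams of Minkowski's quadratic inequality for convex bodies. Its proof is the Fourier argument of compensated compactness, and it is close in spirit to Serre's inequalities for divergence-free tensors \cite{Serre}. Isotropic position and determinant expansions were applied to convex tiles in \cite{Langi,CN26}. The use of the Hopf differential for capillary discs goes back to Nitsche \cite{Nitsche}.

We do not treat all cells with handles. The version of \eqref{main} without topological restriction is reduced to the question, raised in \cite{CN23}, whether a minimizer is a ball; see Remark \ref{rem:handles}.

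\section{Notation and preliminary definitions}

\subsection{Lattices}
We write $d(G)$ for the volume of $\R^3/G$. Two vectors of $G$ are \emph{congruent}, $v\equiv v'$, if $v-v'\in2G$. A \emph{pair} is a set $\{v,-v\}$ with $v\ne0$.

In the lattice $A_3=\{x\in\Z^3\colon x_1+x_2+x_3\text{ even}\}$, the \emph{roots} are the twelve permutations of $(\pm1,\pm1,0)$. We set
\[
X_7\coloneqq\{\text{roots}\}\cup\{\pm(0,0,2)\},\qquad X_8\coloneqq X_7\cup\{\pm(2,0,0)\}.
\]
A subset of $G$ is \emph{of type $X_j$} if some isomorphism $G\to A_3$ maps it onto $X_j$. A set of type $X_7$ can be written as
\begin{equation}\label{eq:X7}
\{\pm b_1\pm b_2\pm b_3\}\cup\{\pm2b_1,\pm2b_2,\pm2b_3\},\qquad|\det(b_1,b_2,b_3)|=d(G)/4,
\end{equation}
where the $2b_i$ correspond to $(1,1,0)$, $(1,-1,0)$, $(0,0,2)$. If the $b_i$ are orthogonal and of equal length, then $G$ is body-centered cubic.

\subsection{Foams}
\begin{definition}[Lattice foam]
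A \emph{lattice foam} is a closed $G$-invariant set $\Sigma\subseteq\R^3$ such that:
\begin{itemize}
\item[{\rm i)}] the components of $\R^3\setminus\Sigma$, called \emph{cells}, are the translates $D+p$, $p\in G$, of a bounded set $D$;
\item[{\rm ii)}] $\Sigma$ obeys Plateau's laws \cite{Taylor}: it is locally $C^1$-diffeomorphic to a plane, to three half-planes with a common edge, or to the cone over the edges of a tetrahedron, and its faces are minimal surfaces meeting at $120^\circ$.
\end{itemize}
We denote by $A$ the area of $\Sigma/G$, by $E$ its graph of edges, and by $L$ the length of $E$.
\end{definition}
A face may have the same cell on both sides. If none does, then $2A=\Per(D)$. Two cells may share several faces.

Kelvin's foam is the lattice foam with the symmetries and the combinatorics of the tiling by regular truncated octahedra \cite{Kelvin,KS}. It is constructed again in the proof of Theorem \ref{thm:box}.

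A \emph{spine} of $\R^3/G$ is a piecewise smooth two-dimensional complex whose complement is an open ball. The boundary of a competitor $D$ in \eqref{main} projects to a spine of area $\Per(D)/2$. We use the following result, proved in \cite{Choe} for irreducible three-manifolds (see also \cite[Section 1]{MNPR}).

\begin{theorem}[Choe]\label{thm:choe}
Every flat torus $\R^3/G$ has a spine of least area, and this spine obeys Plateau's laws. It therefore lifts to a lattice foam with simply connected cells.
\end{theorem}

\subsection{Labels and flows}
We call $D+p$ the cell $p$. If the unit normal $\nu$ of a face $F$ points from the cell $p$ to the cell $q$, the \emph{label} of $F$ is $g_F=q-p$. The set $N$ of nonzero labels is finite and symmetric, and it generates $G$. The divergence theorem in $D$ gives
\begin{equation}\label{eq:div}
\sum_Fg_F\otimes\int_F\nu\,\d\HH^2=d(G)\,I,
\end{equation}
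where each face of $\Sigma/G$ is counted once.

We orient each edge by a unit tangent $\tau$. A \emph{cycle} is an integer function $\theta$ on the edges of $E$ with zero boundary, and its \emph{class} is $\int_E\theta\tau\,\d\HH^1\in G$. Cycles that agree modulo $2$ have congruent classes. A graph with even degrees is an edge-disjoint union of circuits, so it carries a cycle with values $\pm1$. We call this an \emph{Eulerian cycle} of the graph.

\begin{definition}[Flow]
A \emph{flow for} $v\in\R^3$ is a measurable function $\theta\colon E\to[-1,1]$ with $\int_E\theta\tau\,\d\HH^1=2v$. We denote by $Z$ the set of vectors that have a flow.
\end{definition}
Flows need not be cycles. The set $Z$ is compact, convex and symmetric, with support function $n\mapsto\frac12\int_E|n\cdot\tau|$.

\section{Foams of small area}
Throughout this section $\Sigma$ is a lattice foam with $d(G)=1$.

\subsection{An upper bound for the length of the edges}
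\begin{proposition}\label{prop:length}
It holds $3\sqrt3\,L\le(2A)^2$.
\end{proposition}
\begin{proof}
Let $\mu$ be the area measure of $\Sigma/G$ and let $T=(\nu\otimes\nu)\mu$. By Plateau's laws $\Sigma$ is stationary, so the Fourier coefficients satisfy $\hat T(k)k=\hat\mu(k)k$ for every $k$ in the dual lattice. Hence $|\hat T(k)|\ge|\hat\mu(k)|$ for $k\ne0$, in the Hilbert--Schmidt norm. Also $|\hat T(0)|^2\ge A^2/3$, since $\tr\hat T(0)=A$. If $\rho_\varepsilon$ is the Gaussian density of variance $\varepsilon$, Poisson summation gives
\[
\int_{\Sigma/G}\int_\Sigma\rho_\varepsilon(x-y)\big(1-(\nu_x\cdot\nu_y)^2\big)\,\d y\,\d x=\sum_k\hat\rho_\varepsilon(k)\big(|\hat\mu(k)|^2-|\hat T(k)|^2\big)\le\frac23A^2 .
\]
The integrand is nonnegative. We keep only the points $x,y$ lying on different sheets near a compact piece of an edge, and let $\varepsilon\to0$.

There are six ordered pairs of sheets, and for each of them $1-(\nu_x\cdot\nu_y)^2\to3/4$. If $n,n'$ are their inner conormals, the map $(s,t)\mapsto sn-tn'$ has Jacobian $\sqrt3/2$. It sends the positive quadrant onto a sector of $60^\circ$, which has Gaussian measure $1/6$. Each unit of length thus contributes $6\cdot\frac34\cdot\frac2{\sqrt3}\cdot\frac16=\frac{\sqrt3}2$, and we obtain $\frac{\sqrt3}2L\le\frac23A^2$.
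\end{proof}

\subsection{Flows along the edges}
The next lemma is the only place where the topology of the cell is used.
\begin{lemma}\label{lem:width}
If $D$ is simply connected, then $N\subseteq Z$.
\end{lemma}
\begin{proof}
Let $g\in N$. Since rational directions are dense, it suffices to prove that $\int_E|\alpha(\tau)|\ge2|\alpha(g)|$ for each linear form $\alpha$ with $\alpha(G)=\Z$ and $\alpha(g)\neq0$. Let $G_0=G\cap\ker\alpha$. By the coarea formula we have to show that, for almost every plane $P=\{\alpha=t\}$, the torus $P/G_0$ meets $E$ in at least $2|\alpha(g)|$ points.

For almost every $t$, the set $\Sigma\cap P$ is a trivalent graph, possibly with circles, whose vertices lie on the edges of $\Sigma$. The components $U$ of $P\setminus\Sigma$ have bounded diameter. Let $\hat U$ be $U$ with its holes filled. The maximal sets $\hat U$ are disjoint open discs, and their complement is a union of components of the graph. By Euler's formula on $P/G_0$, this complement has twice as many vertices as there are maximal discs.

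Call \emph{row} a family of cells $p+\Z g$. There are $|\alpha(g)|$ rows modulo $G_0$. It is therefore enough to show that every row contains some $U$ with $\hat U$ maximal.

Take a $g$-periodic curve $\sigma$ which runs through the cells of the row and the faces between them, and which crosses $P$ transversally, away from $\Sigma$. Its intersection number with $P$ is $\pm1$. So its intersection number with some maximal $\hat U$ is not zero. Suppose that $U$ lies in a cell outside the row. Then $\sigma$ meets $\hat U$ only in the holes of $U$, and so it links a Jordan curve in $U$ that surrounds all the holes. But this curve is contractible in its cell, which $\sigma$ avoids, a contradiction.
\end{proof}

Let $p,q,r$ be the cells around an edge $e$, ordered so that the faces from $p$ to $q$, from $q$ to $r$ and from $r$ to $p$ induce the orientation $\tau$. The vectors $\pm(q-p)$, $\pm(r-q)$, $\pm(p-r)$ are the \emph{sides} of $e$. For $v\in G$ we set
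\[
\phi_v(e)\coloneqq\det(q-p,r-p,v).
\]
For $g\ne0$ we let $\partial_g$ be the boundary of the sum of the faces with label $g$. It is a cycle of class $0$.

\begin{lemma}\label{lem:phi}
The function $\phi_v$ is a cycle of class $2v$.
\end{lemma}
\begin{proof}
On a face from $p$ to $q$ put $h(x)=\det(p-x,q-x,v)$. This definition is $G$-invariant, and the three functions $h$ around an edge $e$ add up to $\phi_v(e)$ for every $x$. Taking $x=0$ shows that the lift of $\phi_v$ to $\R^3$ is a boundary, so $\phi_v$ is a cycle. For a constant vector $n$, on the face $F$ we have $\operatorname{curl}(hn)=(v\cdot n)g_F-(g_F\cdot n)v$. Stokes' theorem and \eqref{eq:div} give $\int_E\phi_v\,\tau\cdot n=3v\cdot n-v\cdot n$.
\end{proof}

When the cells are arranged in layers, this cycle splits into two halves. Let $\beta\colon G\to\Z$ be a surjective homomorphism with $|\beta|\le1$ on $N$. We say that an edge is \emph{of type $\pm$} if $\beta$ takes a value $k$ on two of its cells and the value $k\pm1$ on the third. For $v\in\ker\beta$, let $\phi_v^\pm$ be the restriction of $\phi_v$ to the edges of type $\pm$. Let $C_v^\pm$ be the set of edges where $\phi_v^\pm$ is odd.

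\begin{lemma}\label{lem:layers}
For each choice of the sign, the following hold.
\begin{itemize}
\item[{\rm i)}] $C_v^\pm$ has an Eulerian cycle whose class lies in $\ker\beta$ and is congruent to $v$.
\item[{\rm ii)}] Let $v'\in\ker\beta$ be not parallel to $v$. Suppose that $|\partial_{v'}|\le1$, that the support $S$ of $\partial_{v'}$ is disjoint from $C_v^\pm$, and that $\phi_v^\pm$ vanishes outside $C_v^\pm\cup S$. Then $C_v^\pm\cup S$ has an Eulerian cycle whose class lies in $\ker\beta$, is congruent to $v$, and is not parallel to $v'$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\phi_v=\phi_v^++\phi_v^-$. Fix $r_0$ with $\beta(r_0)=1$. The chain $\sum\det(g_F,r_0,v)F$, summed over the faces with $\beta(g_F)=0$, has boundary $\phi_v^+-\phi_v^-$. So, by Lemma \ref{lem:phi}, both $\phi_v^\pm$ are cycles of class $v$.

Lift each edge of type $\pm$ to the cover $\R^3/\ker\beta$ so that $k=0$. The cells at a vertex lie in at most two consecutive layers, so all the edges of type $+$ at a vertex have the same $k$, and likewise for type $-$. Hence $\phi_v^\pm$ lifts to a cycle. Its odd part has even degrees, and any Eulerian cycle of it proves i).

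For ii), lift the faces with label $v'$ to the layer $0$ as well. This lifts $C_v^\pm\cup S$ to a graph with even degrees. All its Eulerian cycles agree with $\phi_v^\pm+\partial_{v'}$ modulo $2$. The graph carries $\phi_v^\pm$, so it contains a circuit whose class is not parallel to $v'$. Take an Eulerian cycle of the rest of the graph and add this circuit. One of its two orientations gives a class not parallel to $v'$.
\end{proof}

\subsection{Fourteen neighbours}
\begin{theorem}\label{thm:fourteen}
Let $\Sigma$ be a lattice foam with simply connected cells of unit volume. If $2A\le5.312$, then $N$ is contained in a set of type $X_7$.
\end{theorem}
\begin{proof}
Set $X\coloneqq(G\cap Z)\setminus\{0\}$. By Lemma \ref{lem:width} we have $N\subseteq X$. We shall prove that $X$ is of type $X_7$.

\smallskip
\noindent{\sc Step 1: Bounds on determinants}. Let $\theta_j$ be flows for vectors $v_j$, and let $y_j\in\R^3$. We claim that
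\begin{equation}\label{eq:test}
\Big|\sum_j\theta_jy_j\Big|\le1\ \text{ on }E\qquad\Longrightarrow\qquad\det\Big(\sum_jy_j\otimes v_j\Big)^2<0.55 .
\end{equation}
Indeed, for every orthogonal matrix $R$ we have $L\ge\int_E\tau\cdot R\sum\theta_jy_j=2\sum v_j\cdot Ry_j$. Polar decomposition and the arithmetic-geometric mean inequality give $L\ge6|\det\sum y_j\otimes v_j|^{1/3}$. Proposition \ref{prop:length} gives $L<5.4305<6\cdot0.55^{1/6}$, and the claim follows.

Applying \eqref{eq:test} with $y_j=e_j/\sqrt3$, we get
\begin{equation}\label{eq:det3}
|\det(v_1,v_2,v_3)|\le3\qquad\text{for all }v_1,v_2,v_3\in X .
\end{equation}
Let $\eta_1,\eta_2,\eta_3$ be unit vectors orthogonal to $e_3$ with zero sum. Given $g_1,g_2,g_3,v\in X$ with $g_1+g_2+g_3=0$, assign $\eta_i/\sqrt6$ to $g_i$ and $e_3/\sqrt3$ to $v$. The hypothesis of \eqref{eq:test} holds, as $|\sum\theta_i\eta_i|\le2$. By the Cauchy--Binet formula the determinant is $\pm\det(g_1,g_2,v)/4$. Hence $|\det(g_1,g_2,v)|\le2$, and in particular
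\begin{equation}\label{eq:det2}
|\phi_v|\le2\qquad\text{for all }v\in X .
\end{equation}

\smallskip
\noindent{\sc Step 2: The vectors of $X$ are primitive}. If not, by convexity $2u\in X$ for some primitive $u$. By \eqref{eq:det3}, $|\det(u,x,x')|\le1$ for $x,x'\in X$. So $\phi_u$ is a flow for $u$. Moreover there are $x_1,x_2,x_3\in G$ with zero sum, such that $u,x_1,x_2$ is a basis and every vector of $X$ is $0$ or some $\pm x_i$ modulo $\Z u$.

We apply Lemma \ref{lem:layers} i) with $\beta=\det(u,x_i,\cdot)$ and $v\in\{x_i,x_i+u\}$. The classes obtained are odd multiples of $x_i$ modulo $\Z u$. Scaling the cycles on $C_v^+$ and $C_v^-$ and adding them, we find a flow for a vector of $x_i+\R u$ which vanishes where $\phi_v$ is even. Let $\theta_i$ be the average of these flows over the two choices of $v$.

Where $\phi_u=\pm1$, we have $|\theta_i|\le1/2$. Where $\phi_u=0$, at most two $\theta_i$ are nonzero, because $\sum\phi_{x_i}=0$. Assign $0.55\,\eta_i$ to $\theta_i$, the vector $0.5\,e_3$ to $\phi_u$, and $0.3\,e_3$ to a flow for $2u$. The hypothesis of \eqref{eq:test} holds, since $0.55^2+0.8^2<1$ and $3\cdot0.55^2+0.3^2<1$. But the determinant has modulus $0.55^2\cdot\frac{3\sqrt3}2\cdot1.1>0.86$, a contradiction.

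\smallskip
\noindent{\sc Step 3: Flows which vanish on many edges}. By Step 2 there are two kinds of edges. Either two cells of $e$ coincide, and then all $\phi_v$ and all $\partial_g$ vanish on $e$. Or the sides of $e$ lie in three distinct nonzero congruence classes, and $\phi_v(e)$ is even, for $v\in X$, exactly when $v$ is congruent to a side.

We claim that one can choose a flow $\theta_v$ for each pair $\pm v$ of $X$ so that
\begin{equation}\label{eq:sparse}
\text{if $v\in X$ and $\phi_v(e)$ is even, then $\theta_w=0$ on $e$ for some $w\in X$ with $w\equiv v$.}
\end{equation}
We treat each congruence class separately. By Lemma \ref{lem:det} below, it contains at most two pairs of $X$. If it contains only $\pm v$, then $\phi_v$ vanishes where it is even, and by \eqref{eq:det2} we can take $\theta_v=\phi_v$.

Suppose that it contains $\pm v$ and $\pm v'$. If one of $v,v'$ has a flow which vanishes where $\phi_v$ is even, we take that flow, and any flow for the other vector. So assume that neither has one. In particular both $\phi_v$ and $\phi_{v'}$ take a value $\pm2$. This happens, respectively, on an edge with side $v'$ and on an edge with side $v$.

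Let $a=(v+v')/2$, $b=(v-v')/2$ and $\beta=\det(a,b,\cdot)$. By \eqref{eq:det3} we have $|\beta|\le1$ on $X$. Hence $\beta$ is surjective and $a,b$ is a basis of its kernel. If $ia+jb\in X$, then \eqref{eq:det2} on the two edges above gives $|i+j|\le2$ and $|i-j|\le2$. Therefore
\[
X\cap\ker\beta=\{\pm a,\pm b,\pm v,\pm v'\}.
\]
Consider Eulerian cycles of two edge-disjoint subgraphs, with classes $w_1,w_2\in\ker\beta$ congruent to $v$. Then $(w_1\pm w_2)/2\in X\cup\{0\}$, and this forces $w_1,w_2\in\{\pm v,\pm v'\}$.

We apply this first to the cycles of Lemma \ref{lem:layers} i) on $C^\pm\coloneqq C_v^\pm=C_{v'}^\pm$. Their classes are not parallel, or their sum or difference would be a flow of the kind we have excluded. Up to signs and to exchanging $v$ and $v'$, the class on $C^+$ is $v$ and the class on $C^-$ is $v'$.

Let $S_v,S_{v'}$ be the supports of $\partial_v,\partial_{v'}$. They are disjoint from each other and from $C^\pm$, and $\phi_v$ vanishes outside $C^+\cup C^-\cup S_{v'}$. Lemma \ref{lem:layers} ii) gives an Eulerian cycle of $C^-\cup S_{v'}$ whose class is not parallel to $v'$. This graph is edge-disjoint from $C^+$, so the class is $\pm v$. Combining it with the cycle on $C^+$, we get a flow $\theta_v$ supported in $C^+\cup C^-\cup S_{v'}$. In the same way we get a flow $\theta_{v'}$ supported in $C^+\cup C^-\cup S_v$. This proves \eqref{eq:sparse}.

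\smallskip
\noindent{\sc Step 4: Conclusion}. Let $k$ be the number of pairs of $X$, and let $Q=\sum v\otimes v$, with one term for each pair. Since $X$ generates $G$, it meets at least three congruence classes. So by \eqref{eq:sparse} at least three of the $\theta_v$ vanish on each edge, and in particular $k>3$. Take $y_v=Q^{-1/2}v/\sqrt{k-3}$. Then $|\sum\theta_vy_v|^2\le\sum\theta_v^2/(k-3)\le1$, and \eqref{eq:test} gives
\[
\det Q<0.55\,(k-3)^3 .
\]
By Lemma \ref{lem:det}, the set $X$ is of type $X_7$ or $X_8$.

Suppose that it is of type $X_8$. To the root $(x_1,x_2,x_3)$ we assign the vector
\[
(0.191\,x_1,\ 0.2429\,x_2,\ 0.191\,x_3),
\]
and to $(2,0,0)$ and $(0,0,2)$ we assign $0.236\,e_1$ and $0.236\,e_3$. We check the hypothesis of \eqref{eq:test} using \eqref{eq:sparse}.
\begin{itemize}
\item[a)] If the sides of $e$ are three roots, they lie one in each coordinate plane. The components of $\sum\theta_vy_v$ are then at most $0.618$, $0.4858$, $0.618$ in modulus, so its norm is less than $1$.
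\item[b)] Otherwise, the flows of both pairs of roots of some coordinate plane vanish, and so does the flow of one of the two long vectors. Each remaining plane contributes at worst one of $\pm0.382\,e_1$, $\pm0.4858\,e_2$, $\pm0.382\,e_3$. The largest possible norms are $2\cdot0.382+0.236=1$ and $(0.9716^2+0.236^2)^{1/2}<1$.
\end{itemize}
Since $d(A_3)=2$, the determinant in \eqref{eq:test} has modulus $1.236^2\cdot0.9716/2>0.742$. Its square exceeds $0.55$, a contradiction.
\end{proof}

It remains to prove the arithmetic fact used in Steps 3 and 4.

\begin{lemma}\label{lem:det}
Let $X\subseteq\Z^3$ consist of $k$ pairs of primitive vectors spanning $\R^3$. Assume \eqref{eq:det3}, and that $X\cup\{0\}$ contains all the lattice points of its convex hull. Then each congruence class contains at most two pairs of $X$. Moreover, unless $X$ is of type $X_7$ or $X_8$, the matrix $Q=\sum v\otimes v$, summed over the pairs, satisfies
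\[
\delta\coloneqq\det Q\ge0.55\,(k-3)^3 .
\]
\end{lemma}
\begin{proof}
Three independent congruent vectors have determinant divisible by $4$. Among three coplanar congruent vectors, two have planar determinant divisible by $4$. In both cases three distinct pairs would contradict \eqref{eq:det3}. This proves the first claim, and shows that a plane contains at most six pairs.

By Cauchy--Binet, $\delta$ is the sum of $\det(v_1,v_2,v_3)^2$ over the triples of pairs. For $k=4,\dots,13$ the required bounds, rounded up, are
\[
1,\quad5,\quad15,\quad36,\quad69,\quad119,\quad189,\quad282,\quad401,\quad550 .
\]

\noindent{\sc Case 1: No two pairs are congruent}. For $k=4,5,6,7$, at least $3,8,16,28$ triples are independent modulo $2$, which settles $k\le6$. If $k=7$ and $\delta\le35$, at most one triple has $|\det|>1$. After removing one of its vectors, the other six can be written $e_i$, $e_i-e_j$ in a suitable basis. These are the roots of $A_3$. If $w\in A_3$ is the seventh vector, then $\delta=16+4|w|^2$. So $|w|^2=4$ and $X$ is of type $X_7$.

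\smallskip
\noindent{\sc Case 2: Two pairs are congruent and $k\le8$}. Write them as $a\pm b$, so that $a,b\in X$. As before, $\beta=\det(a,b,\cdot)$ satisfies $|\beta|\le1$ on $X$. Let $j\in\{4,5,6\}$ pairs lie in $\ker\beta$, and let $M$ be the set of the $k-j$ points with $\beta=1$. In the planar metric in which $a,b$ are orthonormal,
\[
\delta\ge(k-j)\big(9+15(j-4)\big)+3\sum_{\{x,y\}\subseteq M}|x-y|^2 .
\]
The last sum is at least $4$ for three points. It is at least $11$ for four points that do not form a unit square. This gives the required bound, except when $j=4$ and $M$ is a unit square. Then $X$ is of type $X_8$.

\smallskip
\noindent{\sc Case 3: $k\ge9$}. We use induction on $k$. Consider the graph on the pairs of $X$ which joins $a$ and $b$ when $a\pm b\in X$. It has at least $k-7$ edges. Either it has two disjoint edges, or it is a triangle, or it is a star.

\emph{Two disjoint edges.} Let $q(v)=v\cdot Q^{-1}v$, and let $w$ maximize $q$ on $X$. We have $\sum q(v)=3$, and $q(a)+q(b)\le q(w)$ for each edge. Hence $q(w)\ge3/(k-2)$. The set $X'=X\setminus\{\pm w\}$ satisfies our hypotheses, and its determinant is $\delta'=(1-q(w))\delta$. If $X'$ is not of type $X_8$, induction gives
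\[
\delta\ge0.55\,(k-4)^3\,\frac{k-2}{k-5}\ge0.55\,(k-3)^3 .
\]
If $X'=X_8$, then $k=9$ and $\delta=64+8(w_1^2+2w_2^2+w_3^2)\ge120$.

\emph{A triangle $a,b,c$.} Here $k\le10$. If $a,b,c$ are independent, they form a basis by \eqref{eq:det3}. Together with their sums and differences they give $Q=5I$. So $\delta=125$ for $k=9$, and $\delta\ge200$ for $k=10$. If they are coplanar, we may take $c=a+b$. The six pairs in their plane then have planar determinant $48$, and $\delta\ge48(k-6)$.

\emph{A star with centre $c$.} Project along $c$. Let $\pm\bar x_1,\dots,\pm\bar x_t\in\Z^2$ be the nonzero projections, and let $n_i\le4$ be the number of points over $\bar x_i$. Then $\sum n_i=k-1$. The graph has $\sum(n_i-2)_+\ge k-7$ edges, so $\sum\min(n_i,2)\le6$.

The $\bar x_i$ are pairwise independent. Indeed, if $a$ is joined to $c$, then $|\det(a,c,\cdot)|\le1$ on $X$, so only vectors $ia+jc$ with $i\ge2$ need to be excluded. For $i\ge3$ such a vector violates \eqref{eq:det3} together with one of $a\pm c$. For $i=2$ it is congruent to $c$, and gives an edge not containing $c$.

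Splitting off the coordinate along $c$ by a Schur complement, we obtain
\[
\delta\ge\Big(1+\sum_i\frac{n_i^3-n_i}{12}\Big)\sum_{i<j}n_in_j\det(\bar x_i,\bar x_j)^2 .
\]
The possible $(n_i)$ are listed below, each with the bound obtained from $\det(\bar x_i,\bar x_j)^2\ge1$.
\[
\begin{array}{c|l}
k&(n_i)\colon\text{bound}\\\hline
9&(4,4)\colon176,\quad(4,3,1)\colon152,\quad(4,2,2)\colon140,\quad(4,2,1,1)\colon136.5,\\
&(4,1,1,1,1)\colon132,\quad(3,3,2)\colon115.5,\quad(3,3,1,1)\colon110\\
10&(4,4,1)\colon264,\quad(4,3,2)\colon221,\quad(4,3,1,1)\colon216,\quad(3,3,3)\colon189\\
11&(4,4,2)\colon368,\quad(4,4,1,1)\colon363,\quad(4,3,3)\colon330\\
12&(4,4,3)\colon520\\
13&(4,4,4)\colon768
\end{array}
\]
Only $(3,3,2)$ and $(3,3,1,1)$ need more. If some planar determinant is at least $2$, as always happens for four vectors, their bounds rise to at least $125$.

There remains $(3,3,2)$ with $\bar x_1+\bar x_2+\bar x_3=0$. The centres of the three fibres have heights $z_1,z_2\in\Z$ and $z_3\in\Z+\frac12$. The Schur complement contains the further term $\min_\ell\sum n_i(z_i-\ell(\bar x_i))^2$, where $\ell$ runs over the linear forms. This is at least $\frac14/\sum n_i^{-1}=\frac3{14}$, which raises the bound to $120$.
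\end{proof}

\section{Optimality of the Kelvin cell}

\subsection{Reduction to a box}
Let $\psi$ be the support function of the convex body
\[
W\coloneqq\Big\{w\in\R^3\colon\sum_i\big(|w_i|+\tfrac12\big)^2\le1\Big\}.
\]
It is a norm, even in each coordinate. Let $\Delta$ be the spherical triangle $\{|\nu|=1,\ \nu_i\ge\frac12\text{ for all }i\}$. For $m\in\{\pm1\}^3$ we have
\begin{equation}\label{eq:psi}
\big(\tfrac1{\sqrt2}-\tfrac12\big)|\nu_i|\le\psi(\nu)\le|\nu|-\tfrac12\,m\cdot\nu ,
\end{equation}
with equality on the right if $m=(1,1,1)$ and $\nu\in\Delta$.

Let $d=(d_1,d_2,d_3)$ have positive entries with product $1$. A set $O$ of finite perimeter in the torus $\prod_i\R/2d_i\Z$ is \emph{admissible} if $O+d$ is its complement. We define
\[
\FF(d,O)\coloneqq\frac12\sum_i\frac1{d_i}+\frac18\Per_\psi(O),\qquad f(d)\coloneqq\inf\{\FF(d,O)\colon O\text{ admissible}\},
\]
where $\Per_\psi(O)=\int_{\partial^*O}\psi(\nu)\,\d\HH^2$.

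We shall use Steiner symmetrization along closed lines in a coordinate direction. It replaces each section of $O$ by a centered arc of the same length $\ell$. It does not increase $\Per_\psi$, by the classical argument: where the boundary consists of $2r$ graphs $h_j$ in the direction $e_1$, convexity and evenness give $\sum_j\psi(1,\nabla h_j)\ge\psi(2r,\nabla\ell)\ge2\psi(1,\nabla\ell/2)$.

\begin{proposition}\label{prop:box}
Let $\Sigma$ be a lattice foam with $d(G)=4$ and with $N$ contained in the set \eqref{eq:X7}. Then $A\ge4f(d)$ for some $d$ with $d_1=|b_1|$.
\end{proposition}
\begin{proof}
Choose orthonormal coordinates in which the matrix $B$ with columns $b_i$ is upper triangular, with positive diagonal $d$. Write $g_F=Bm_F$. Then $m_F\in\{\pm1\}^3$, in which case we call $F$ odd, or $m_F\in\{0,\pm2e_i\}$. By \eqref{eq:div} and \eqref{eq:psi},
\[
A=2\tr B^{-1}+\sum_F\int_F\big(1-\tfrac12m_F\cdot\nu\big)\ge2\sum_i\frac1{d_i}+\sum_{F\text{ odd}}\int_F\psi(\nu).
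\]
Let $O$ be the union of the cells $p\in2B\Z^3$. The last sum is $\frac12\Per_\psi(O)$ in the torus $\R^3/2B\Z^3$, and $O+b_1+b_2+b_3$ is the complement of $O$.

Symmetrize $O$ along $e_1$ about the plane $x_1=0$. The new set has the same periodicity and complementarity properties, with $b_2,b_3$ replaced by their projections to $e_1^\perp$. In particular it has the period $2d_2e_2$. Symmetrizing along $e_2$ then makes $B$ diagonal, and gives an admissible set.
\end{proof}

\subsection{The problem in a box}
\begin{theorem}\label{thm:box}
The function $f$ attains its minimum only at $d=(1,1,1)$, and
\[
2^{5/3}\min f=\Per(\KK)<5.312 .
\]
\end{theorem}
\begin{proof}
The function $f$ is continuous and proper. We fix a minimum point $d$, and set $\Pi=\prod_i[-d_i/2,d_i/2]$.

A subset of $\Pi$ which $x\mapsto-x$ exchanges with its complement extends, by reflection in the walls, to an admissible set $O$. Let $H$ be its boundary inside $\Pi$, and let $s_i$ be the area of its trace on the wall $x_i=d_i/2$. The divergence theorem gives $\int_H\nu_i=d_i^{-1}-2s_i$. So \eqref{eq:psi} and the arithmetic-geometric mean inequality yield
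\begin{equation}\label{eq:E}
3\cdot2^{-5/6}-(\sqrt2-1)s_i\le\FF(d,O)\le\EE(H)\coloneqq\HH^2(H)+s_1+s_2+s_3 .
\end{equation}
Equality holds on the right if the normal of $H$ lies in $\Delta$.

In the unit cube, take the cone from the origin over the twelve-sided polygon whose vertices are, alternately, the permutations of $(\frac12,-\frac12,0)$ and of $\pm(0.5,-0.24,-0.24)$. It has $\EE=3\sqrt{0.1828}+0.39$. Therefore
\begin{equation}\label{eq:num}
\min f<1.673<3\cdot2^{-5/6},\qquad2^{5/3}\cdot1.673<5.312 .
\end{equation}

\smallskip
\noindent{\sc Step 1: Smooth minimizers}. Average $\psi$ over rotations, against a smooth conjugation-invariant probability density supported within $1/n$ of the identity, and add $|\cdot|/n$. We obtain smooth elliptic norms $\psi_n\to\psi$, even in each coordinate.

Let $O_n$ minimize $\Per_{\psi_n}$ among admissible sets. We symmetrize it in the three directions and translate it. Then $O_n$ is obtained from $\Pi$ by reflection, and its indicator function is nonincreasing in each coordinate on $\Pi$. Any perturbation in a small ball can be made admissible by the complementary perturbation in the ball translated by $d$. So $O_n$ is a local minimizer, and its boundary is smooth, since boundaries minimizing a smooth elliptic integrand in $\R^3$ are smooth \cite{ASS}. By symmetry it meets the walls orthogonally.

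By \eqref{eq:E} and \eqref{eq:num}, the numbers $s_i(O_n)$ stay away from zero for large $n$. So the vertices of $\Pi$ in $O_n$ are those with at most one positive coordinate. By monotonicity, $H_n=\partial O_n\cap\Pi$ is a graph in the direction $(1,1,1)$, bounded by one arc on each wall. It is thus a disc with six right angles, and $\partial O_n$ has Euler characteristic $-4$. By the strong maximum principle for the linearized equation, each $\nu_i$ is positive inside $H_n$.

The Euler--Lagrange equation is $\tr(R\,\d\nu)=0$, where $R$ is the Hessian of $\psi_n$ on $\nu^\perp$. Hence the Gauss curvature is negative except at isolated points, and the Gauss map is a covering branched at these points \cite{Jenkins}. By Gauss--Bonnet it has two sheets. On $H_n$ they are exchanged by $x\mapsto-x$. The centre of $\Pi$ and its reflections account for all eight branch points.

Let $a_n$ be the normal at the centre. The inverse of the Gauss map of $H_n$ is a smooth two-valued map $\pm Y_n$ on the closed positive octant of the sphere, minus $a_n$. Its differential $S$ is symmetric, and
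\begin{equation}\label{eq:EL}
\tr(RS^{-1})=0,\qquad\int|\det S|=\tfrac12\HH^2(H_n)\le C .
\end{equation}
On the side $\nu_i=0$ of the octant, the $i$-th component of $Y_n$ is $\pm d_i/2$.

\smallskip
\noindent{\sc Step 2: Passage to the limit}. On compact subsets of the interior of $\Delta$, the matrix $R$ is a multiple of the identity for large $n$. There $Y_n$ is conformal and harmonic. Along a subsequence $a_n\to a$, and $\pm Y_n$ converges locally smoothly on $\operatorname{int}\Delta\setminus\{a\}$ to a conformal harmonic map $\pm Y$ into $\Pi$. It has finite energy, and
\begin{equation}\label{eq:lsc}
\frac12\sum_i\frac1{d_i}+2\int_\Delta\psi\,|\det\d Y|\le f(d).
\end{equation}

We claim that the $i$-th component of $Y$ has trace $\pm d_i/2$ on the side $\nu_i=\frac12$ of $\Delta$. Take $i=1$, and write $\nu=(\sin\vartheta,\cos\vartheta\cos\varphi,\cos\vartheta\sin\varphi)$. Let $J$ be a compact interval of values of $\varphi$, interior to the range of that side and avoiding the longitude of $a$. For $\varphi$ near $J$, the function $\psi+\frac12(\nu_2+\nu_3)$ equals $\frac{\sqrt3}2\cos\vartheta$ if $|\vartheta|\le\pi/6$, and equals $1-\frac12\sin\vartheta$ in $\Delta$.

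So on $[0,\pi/6+\eta]\times J$, for small $\eta>0$, the norm $\psi_n$ is a linear function plus a function $h_n(\vartheta)$. The $h_n$ converge in $C^1$. Thus $R$ is diagonal there, with $R_{\varphi\varphi}=h_n-h_n'\tan\vartheta\ge\frac12$ and $R_{\vartheta\vartheta}=h_n+h_n''$. Moreover $\int_0^{\pi/6+\eta}R_{\vartheta\vartheta}\,\d\vartheta\to\eta$. By \eqref{eq:EL} we have $S_{\vartheta\vartheta}^2\le2R_{\vartheta\vartheta}|\det S|$. Since $\partial_\vartheta Y_n\cdot e_1=S_{\vartheta\vartheta}\cos\vartheta$, the Cauchy--Schwarz inequality gives
\[
\limsup_{n\to\infty}\int_J\int_0^{\pi/6+\eta}|\partial_\vartheta Y_n\cdot e_1|\,\d\vartheta\,\d\varphi\le C\sqrt\eta .
\]
The claim follows as $\eta\to0$. The sign is locally constant along the side, because $Y$ has finite energy.

\smallskip
\noindent{\sc Step 3: The limit is an explicit hexagon}. Identify $\Delta$ conformally with the unit disc, with coordinate $w$, so that the corners are the cube roots of unity. By Schwarz reflection of the $i$-th component and conformality, $Y$ is smooth up to the open side $\nu_i=\frac12$. Its derivative along that side is orthogonal to $e_i$ and to $\nu$, so it is tangent to the side. Hence the Hopf differential $\Phi$, the $(2,0)$-part of $\d Y\cdot\d\nu$, is real along the sides. It is holomorphic and integrable. So it extends by reflection, with at most simple poles at the corners.

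Suppose that $a\notin\operatorname{int}\Delta$. Then $\Phi$ is single-valued and has at most three simple poles on the sphere, so it vanishes. Thus $Y$ is constant, equal to a vertex of $\Pi$. Points of $H_n$ approach this vertex, and by monotonicity some $s_i(O_n)$ tends to zero. This was excluded in Step 1.

So $a$ is a point of the open disc, and $Y$ is an odd harmonic map on the double cover branched at $a$. It is not constant. The quartic differential $\Phi^2$ has at most simple poles at $a$ and $1/\bar a$, and its divisor has degree $-8$. Therefore
\begin{equation}\label{eq:hopf}
\Phi^2=\frac{c\,\d w^4}{(w-a)(1-\bar aw)(w^3-1)^2},\qquad c\ne0 .
\end{equation}
The length element of $Y$ is a constant multiple of $|\Phi|/|\d\nu|$. At a corner $w_0$ it is of order $|w-w_0|^{-\gamma}|\d w|$, where $\pi\gamma=\arccos\frac13$ is the angle of $\Delta$. So $Y$ is an immersion, continuous up to the boundary. On the boundary,
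\begin{equation}\label{eq:ds}
\d s=\frac{\d\sigma(w)}{|w-a|},
\end{equation}
where $\sigma$ is a finite measure invariant under the six symmetries of $\Delta$.

Let $H$ be the image of $Y$. Its boundary consists of six arcs, one on each wall. The arcs on the walls $x_i=\pm d_i/2$ are tangent to $\nu\times e_i$, so along them the two other coordinates vary strictly, in opposite senses. It follows that the arc on $x_i=d_i/2$ cuts off the corner where the other two coordinates are negative.

The projection of $H$ along $e_3$ is a local diffeomorphism. The projected boundary has winding number at most one in modulus, because $x_1$ is monotone on two complementary arcs of it. So $H$ is a graph, and it divides $\Pi$ into two parts exchanged by $x\mapsto-x$. By \eqref{eq:E} and \eqref{eq:lsc}, $\EE\coloneqq\EE(H)=\min f$.

\smallskip
\noindent{\sc Step 4: The box is a cube}. Let $\EE_i$ be the derivative of $\EE$ when $H$ and $\Pi$ are stretched by the factor $1+\varepsilon$ in the direction $e_i$. The $\EE_i$ are equal by minimality, and their sum is $2\EE$. So $\EE_i=2\EE/3$. Directly, $\EE_i=\EE-\int_H\nu_i^2-s_i$. Since $\nu_2>\frac12$ inside $H$, this gives
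\begin{equation}\label{eq:stress}
\frac23\EE=2\int_H\nu_2^2+2s_2>\int_H\nu_2+2s_2=d_1d_3 .
\end{equation}

We compute $\EE_i$ in a second way. Let $\ell_i$ be the length of the arc on the wall $x_i=d_i/2$, and let $l_{ij}$ be its extent in the direction $e_j$. The first variation of $\HH^2(H)$ in the direction $e_1$ is $\int_{\partial H}x_1n_1$, where $n$ is the outer conormal. On the wall $x_i=d_i/2$ we have $n=\frac{\sqrt3}2e_i-\frac12n'$, where $n'$ is the outer normal of the corner region within the wall. The walls orthogonal to $e_1$ contribute $\frac{\sqrt3}2d_1\ell_1$. By the planar divergence theorem, those orthogonal to $e_2$ contribute $\frac12d_1l_{23}-s_2$, and similarly for $e_3$. The variation of $s_1+s_2+s_3$ is $s_2+s_3$. Hence, for $\{i,j,k\}=\{1,2,3\}$,
\[
\EE_i=d_i\lambda_i,\qquad2\lambda_i\coloneqq\sqrt3\,\ell_i+l_{jk}+l_{kj},\qquad d_i=l_{ji}+l_{ki}.
\]

Call $ij$ the half of the side $\nu_i=\frac12$ adjacent to the side $\nu_j=\frac12$. Identify the six half-sides by the symmetries of $\Delta$, and let $\rho_{ij}$ be the function $|w-a|^{-1}$ on $ij$. On $ij$, the unit tangent of $\partial H$ has $|\tau_j|=p$ and $|\tau_k|=q$, where $p=2\nu_k/\sqrt3$ and $q=2\nu_j/\sqrt3$ satisfy $p\ge q\ge1/\sqrt3$. By \eqref{eq:ds},
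\[
\ell_i=\int(\rho_{ij}+\rho_{ik})\,\d\sigma,\qquad l_{ij}=\int(p\rho_{ij}+q\rho_{ik})\,\d\sigma .
\]

Suppose that $a\ne0$. After permuting the axes, $a/|a|$ lies in the closed half-side $12$. Set
\[
\xi=\rho_{12}-\rho_{32},\qquad\upsilon=\rho_{13}-\rho_{31},\qquad\zeta=\rho_{21}-\rho_{23}.
\]
Of two mirror images, the one on the same side as $a$ is nearer to $a$. So $\xi>0$ and $\upsilon\ge0$. For the same reason $\rho_{12}\ge\rho_{21}$ and $\rho_{23}\ge\rho_{32}$, so that $\zeta\le\xi$. The formulas above give
\begin{align*}
d_3-d_1&=\int\big(q\xi+p\upsilon-(p-q)\zeta\big)\,\d\sigma\ge\int(2q-p)\,\xi\,\d\sigma>0,\\
2(\lambda_1-\lambda_3)&=\int\big((\sqrt3-p)\xi+(\sqrt3-q)\upsilon-(p-q)\zeta\big)\,\d\sigma .
\end{align*}
Subtracting, we find
\[
2(d_3-d_1)-2(\lambda_1-\lambda_3)\ge\int\big((3q-\sqrt3)\xi+(2p+q-\sqrt3)\upsilon\big)\,\d\sigma\ge0 .
\]
On the other hand, \eqref{eq:stress} gives
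\[
\lambda_1-\lambda_3=\frac23\EE\,\frac{d_3-d_1}{d_1d_3}>d_3-d_1,
\]
a contradiction.

Hence $a=0$, and $d=(1,1,1)$. By \eqref{eq:hopf}, the surface $H$ is invariant under the permutations of the coordinates. It is a minimal hexagon in the unit cube, meeting the walls at the constant angle $60^\circ$. Its eight reflections about the vertex $-d/2$, together with six flat faces, bound the Kelvin cell of volume $4$. This cell has area $8\EE$, so $\Per(\KK)=8\EE/4^{2/3}=2^{5/3}\min f$.
\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{thm:main}
Let $G$ be a lattice in $\R^3$ with $d(G)=1$. Every spine of $\R^3/G$ has area at least $\frac12\Per(\KK)$. In particular, every piecewise smooth fundamental domain $D$ for $G$ which is homeomorphic to a ball satisfies
\[
\Per(D)\ge\Per(\KK).
\]
Equality holds for the Kelvin cell, and is possible only if $G$ is body-centered cubic.
\end{theorem}
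\begin{proof}
By Theorem \ref{thm:choe}, it is enough to consider a lattice foam with simply connected cells. If $2A>5.312$, then $2A>\Per(\KK)$ by Theorem \ref{thm:box}. Otherwise, by Theorem \ref{thm:fourteen}, the labels lie in a set \eqref{eq:X7}. Rescale so that $d(G)=4$. Proposition \ref{prop:box} and Theorem \ref{thm:box} give $2A\ge8\min f=4^{2/3}\Per(\KK)$, which is the stated bound.

In case of equality $d=(1,1,1)$, so $|b_1|=1$. We can reorder the $b_i$, so all three have length $1$. Their determinant is $\pm1$, hence they are orthonormal.
\end{proof}

\begin{remark}
The Weaire--Phelan partition has smaller area than Kelvin's foam \cite{KS}. By Theorem \ref{thm:main}, it has smaller area than every lattice tiling by topological balls. So no such tiling solves Kelvin's original problem.
\end{remark}

\begin{remark}\label{rem:handles}
Without the topological restriction, problem \eqref{main} has a minimizer \cite{CN23}, which is the cell of a lattice foam \cite{Choe,CN23}. Simple connectivity enters our argument only through the linking number in Lemma \ref{lem:width}, where $H_1(D;\R)=0$ suffices. The Kelvin cell therefore solves the unrestricted problem as soon as one minimizer has no handles. We do not prove here that this is the case.
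\end{remark}

\begin{thebibliography}{99}
\bibitem{CN22} A. Cesaroni and M. Novaga, \emph{Periodic partitions with minimal perimeter}, arXiv:2212.11545.
\bibitem{CN23} A. Cesaroni and M. Novaga, \emph{Minimal periodic foams with equal cells}, arXiv:2302.07112.
\bibitem{CN26} A. Cesaroni and M. Novaga, \emph{The truncated octahedron minimizes surface area among parallelohedra of equal volume}, arXiv:2609.02384.
\bibitem{Choe} J. Choe, \emph{On the existence and regularity of fundamental domains with least boundary area}, J. Differential Geom. \textbf{29} (1989), 623--663.
\bibitem{Hales} T. C. Hales, \emph{The honeycomb conjecture}, Discrete Comput. Geom. \textbf{25} (2001), 1--22.
\bibitem{HS} T. Hales and L. Song, \emph{The truncated octahedral conjecture}, arXiv:2609.00997.
\bibitem{Jenkins} H. B. Jenkins, \emph{On two-dimensional variational problems in parametric form}, Arch. Rational Mech. Anal. \textbf{8} (1961), 181--206.
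\bibitem{KS} R. Kusner and J. M. Sullivan, \emph{Comparing the Weaire--Phelan equal-volume foam to Kelvin's foam}, Forma \textbf{11} (1996), 233--242.
\bibitem{Langi} Z. L\'angi, \emph{An isoperimetric problem for three-dimensional parallelohedra}, Pacific J. Math. \textbf{316} (2022), 169--181.
\bibitem{MNPR} B. Martelli, M. Novaga, A. Pluda and S. Riolo, \emph{Spines of minimal length}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 1067--1090.
\bibitem{Nitsche} J. C. C. Nitsche, \emph{Stationary partitioning of convex bodies}, Arch. Rational Mech. Anal. \textbf{89} (1985), 1--19.
\bibitem{NN} F. Nobili and M. Novaga, \emph{Lattice tilings with minimal perimeter and unequal volumes}, arXiv:2406.12461.
\bibitem{ASS} R. Schoen, L. Simon and F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. \textbf{139} (1977), 217--265.
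\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.
\bibitem{Taylor} J. E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. (2) \textbf{103} (1976), 489--539.
\bibitem{Kelvin} W. Thomson (Lord Kelvin), \emph{On the division of space with minimum partitional area}, Acta Math. \textbf{11} (1887), 121--134.
\bibitem{WP} D. Weaire and R. Phelan, \emph{A counter-example to Kelvin's conjecture on minimal surfaces}, Philos. Mag. Lett. \textbf{69} (1994), 107--110.
\end{thebibliography}

\end{document}
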